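\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{examples}[theorem]{Examples}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\on}{\operatorname}
\newcommand{\wh}{\widehat}

\begin{document}

\title[Endpoint estimates for averages along curves]{Singular Lie filtrations and endpoint estimates for averages along curves}
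\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use weightings of singular Lie filtrations to prove the endpoint $L^p$-improving estimates for averages along curves that were left open by Tao and Wright. The result is complete for real analytic families of curves, and for smooth families satisfying a finite generation condition. For arbitrary smooth families it covers all but the two unbounded edges of the Newton polygon.
\end{abstract}
\maketitle

\section{Introduction}
A \emph{double fibration by curves} is a pair of submersions
\[ N_1\xleftarrow{\ \pi_1\ } M\xrightarrow{\ \pi_2\ } N_2\]
with one-dimensional fibers, such that $(\pi_1,\pi_2)$ is an immersion. We assume $n=\dim M\ge 3$. Each point of $N_2$ determines a curve in $N_1$, and averaging over these curves defines a generalized Radon transform. On a neighborhood $U$ of a point $m\in M$, it is described by the bilinear form
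\[ \B(f_1,f_2)=\int_U \pi_1^*f_1\ \pi_2^*f_2,\]
taken with respect to a smooth positive measure. The \emph{$L^p$-improving problem} asks for which exponents one has, for $U$ sufficiently small,
\begin{equation}\label{eq:strong}
|\B(f_1,f_2)|\le C\,\|f_1\|_{L^{p_1}}\|f_2\|_{L^{p_2}}.
\end{equation}
H\"older's inequality takes care of the range $1/p_1+1/p_2\le 1$. The remaining exponents are parametrized by points $b=(b_1,b_2)$, where
\begin{equation}\label{eq:exponents}
\frac{1}{p_j}=\frac{b_j}{b_1+b_2-1}.
\end{equation}

Tao-Wright \cite{TW} solved this problem up to endpoints. Let $X_j$ be a vector field spanning $\ker T\pi_j$, and suppose that the iterated brackets of $X_1,X_2$ span $T_mM$. Each bracket has a degree in $\Z^2$, counting the occurrences of $X_1$ and $X_2$. The total degrees of the bases of $T_mM$ made of such brackets generate a \emph{Newton polygon} $\PP\subset\R^2$. By the main theorem of \cite{TW}, the estimate \eqref{eq:strong} holds if $b$ is in the interior of $\PP$, and fails if $b\notin\PP$. The proof loses an arbitrarily small power, and the case $b\in\p\PP$ was left open.

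Endpoint estimates are known in a number of special cases. For curves in the plane they were obtained by Bak-Oberlin-Seeger \cite{BOS} under finite type conditions on both sides, and by Lee \cite{Lee} for a class of analytic families. For convolution with the moment curve, Christ \cite{Ch1} proved the restricted weak type estimate and Stovall \cite{St1} the strong type estimate. Gressman \cite{Gr} established restricted weak type estimates for averages on polynomial curves. The most general strong type result that we know of is due to Christ-Dendrinos-Stovall-Street \cite{CDSS}. It also covers weighted and multilinear forms, but it requires that the vector fields generate a nilpotent Lie algebra and have polynomial flows. To our knowledge, the endpoint problem has remained open for general real analytic families.

Loizides-Meinrenken \cite{LM} studied \emph{singular Lie filtrations}, that is, bracket-compatible filtrations of the sheaf of vector fields by locally finitely generated submodules. They showed that such a filtration determines a weighting along any clean submanifold, and that this weighting is recovered by flowing out along the filtration. In this article we apply their point of view to the Newton polygon. Every supporting line of $\PP$ gives a filtration of the vector fields. If the line has negative slope, this is a singular Lie filtration. For the horizontal and vertical supporting lines, finite generation is a condition; when it holds, we call the corresponding unbounded edge of $\PP$ \emph{tame}. Our main result is as follows (see Theorem \ref{th:main} and Corollary \ref{cor:analytic}).
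\bigskip

\noindent{\bf Theorem.} The estimate \eqref{eq:strong} holds for every $b\in\PP$ that does not lie on a non-tame unbounded edge. In particular, for a real analytic double fibration by curves it holds if and only if $b\in\PP$.
\bigskip

Both edges are also tame for smooth families that are of finite type on both sides, in any dimension. We obtain \eqref{eq:strong} in a stronger form, with Lorentz norms on the right hand side. The theorem does not decide the case of a non-tame edge, which can only occur for non-analytic data.

The proof starts from the weighting at $m$, which lets us read off $\PP$ from the Jacobian of the map that flows alternately along $X_1$ and $X_2$. Finite generation is then used to rescale this map, via Street's quantitative Frobenius theorem \cite{Str}. The main step is Proposition \ref{prop:gain}, an estimate for characteristic functions that \emph{gains} a power of a certain ratio $R$. The point is that the losses in the method of refinements \cite{Ch1,TW} can be measured in terms of $R$, rather than in terms of the size of the sets, so that the gain absorbs them. The same gain gives the strong type estimate, by Schur's test. The idea of deriving strong type bounds from the rigidity of near-extremal sets goes back to Christ \cite{Ch2}, and was developed in \cite{St1,CDSS}. Related mixed norm estimates, away from the endpoints, were proved by Christ-Erdo\u{g}an \cite{CE}.

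\section{Weightings and the Newton polygon}
All considerations are local near $m$. We write $f\lesssim g$ for an inequality $f\le Cg$, where $C$ depends only on data that have been fixed. Lebesgue measure is denoted by $|\cdot|$, and sets are taken to be Borel.

\subsection{Weightings}
Following \cite{LM}, a \emph{singular Lie filtration} is a sequence
\[ \X_M=\HH_{-r}\supseteq\cdots\supseteq\HH_{-1}\supseteq\HH_0\]
of locally finitely generated $C^\infty_M$-submodules with $[\HH_{-i},\HH_{-k}]\subseteq\HH_{-i-k}$. We need their construction of weightings for the case of a point. For filtrations generated by a distribution, this case is the existence of privileged coordinates \cite{Bel}.

\begin{theorem}\cite[Theorem 4.1]{LM}\label{th:LM}
Let $\HH_\bullet$ be a singular Lie filtration with $\HH_0=0$. There are coordinates $y_1,\ldots,y_n$ centered at $m$, with weights $\nu_1,\ldots,\nu_n\ge1$, such that $\HH_{-i}|_m$ is spanned by the $\p/\p y_k$ with $\nu_k\le i$, and every $X\in\HH_{-i}$ has filtration degree $-i$.
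\end{theorem}

Let $D_\eps$ be the dilation $y_k\mapsto\eps^{\nu_k}y_k$. The last property means that $\eps^iD_\eps^*X$ converges in $C^\infty$, as $\eps\to0$, to a \emph{homogeneous approximation} $X^{[-i]}$. Homogeneous approximation is compatible with brackets, and the value of $X^{[-i]}$ at the origin is the class of $X|_m$ in $\HH_{-i}|_m/\HH_{-i+1}|_m$.

\subsection{The filtrations of a double fibration}
Let $X_1,X_2$ be vector fields that are linearly independent and bracket generating at $m$. For a word $w$ in the letters $1,2$, let $X_w$ be the corresponding iterated bracket, and let $\deg w=(\deg_1w,\deg_2w)$ count the letters. The Newton polygon $\PP$ is the convex hull of the quadrants
\[ \deg w_1+\cdots+\deg w_n+\R^2_{\ge0},\]
where $X_{w_1},\ldots,X_{w_n}$ ranges over the bases of $T_mM$ consisting of brackets. In such a basis, at most one word omits a given letter. Hence $b_j\ge n-1\ge2$ for all $b\in\PP$. We denote by $\mathsf{E}_j$ the closed unbounded edge of $\PP$ on which $b_j$ is minimal.

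For nonzero $a\in\Z^2_{\ge0}$, let $\HH^a_{-i}$ be the submodule generated by all $X_w$ with $a\cdot\deg w\le i$. This is the smallest bracket-compatible filtration with $X_j\in\HH^a_{-a_j}$. In particular, it is unchanged if the $X_j$ are multiplied by non-vanishing functions. If $a_1,a_2>0$, each $\HH^a_{-i}$ involves finitely many words, so we obtain a singular Lie filtration near $m$. For the standard basis vectors $a=e_1,e_2$ this need not be the case.

\begin{definition}
The edge $\mathsf{E}_j$ is \emph{tame} if $\HH^{e_j}_\bullet$ is a singular Lie filtration near $m$.
\end{definition}

\begin{examples}\label{ex:tame}\
\begin{enumerate}
\item[(a)] If $X_1,X_2$ are real analytic, both edges are tame, since an increasing sequence of coherent analytic subsheaves of a coherent sheaf is locally stationary.
\item[(b)] If $X_1,X_2$ generate a nilpotent Lie algebra, both edges are tame.
\item[(c)] Suppose $X_2$ and the brackets $\on{ad}_{X_2}^kX_1$, $k\ge0$, span $T_mM$. Then $\HH^{e_1}_{-1}=\X_M$ near $m$, so $\mathsf{E}_1$ is tame. We say that the family is of \emph{finite type on both sides} if this condition also holds with the indices reversed.
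\item[(d)] On $\R^3$ with coordinates $s,x,z$, let $X_1=\p_x+(sx+e^{-1/s^2})\p_z$ and $X_2=\p_s$. At the origin, $\mathsf{E}_1$ is not tame, because the ideal generated by the derivatives of $e^{-1/s^2}$ of order $\ge2$ is not finitely generated.
\end{enumerate}
\end{examples}

\subsection{Alternating flows}
Let $j_1,\ldots,j_n$ be one of the two alternating sequences in $\{1,2\}$, and put
\[ \Phi_x(t_1,\ldots,t_n)=e^{t_nX_{j_n}}\circ\cdots\circ e^{t_1X_{j_1}}(x).\]
The monomial $t^\beta$ is given the degree $\deg\beta=\sum_i\beta_ie_{j_i}\in\Z^2$, and we write $\ee=\sum_{i=1}^ne_{j_i}$. The next result is close to a description of Newton polytopes by Stovall \cite{St2}. We will need it for each of the two sequences separately.

\begin{proposition}\label{prop:newton}
For every vertex $b$ of $\PP$, the Taylor series of $\det D\Phi_m$ at $t=0$ contains a monomial of degree $b-\ee$. In particular, it is not zero.
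\end{proposition}
\begin{proof}
Let $a\in\Z^2_{>0}$, and apply Theorem \ref{th:LM} to $\HH^a_\bullet$. A basis of brackets has at most $\dim\HH^a_{-i}|_m$ members with $a\cdot\deg w\le i$, and there is a basis for which equality holds for all $i$. Hence
\[ \nu_1+\cdots+\nu_n=\min\{a\cdot b'\colon b'\in\PP\}.\]
The brackets of the homogeneous approximations $\wh X_j=X_j^{[-a_j]}$ span the tangent space at the origin. Furthermore $\wh X_j|_0\ne0$, since $\HH^a_{-a_j+1}|_m$ lies in the span of the other vector field.

Let $\wh\Phi_i(t_1,\ldots,t_i)$ be the result of applying the first $i$ flows of the $\wh X_j$ to the origin. We claim that $\wh\Phi_i$ is an immersion at points arbitrarily close to $0$, by the argument of Krener \cite{Kr}. For $i=1$ this is clear. Suppose $\wh\Phi_i$ embeds a small open set near $0$, with $i<n$. The image is tangent to $\wh X_{j_i}$. It cannot be everywhere tangent to $\wh X_{j_{i+1}}$, since it would then be tangent to all brackets. At a parameter $t$ where tangency fails, $\wh\Phi_{i+1}$ is an immersion at $(t,0)$. This proves the claim.

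Write $\eps^at=(\eps^{a_{j_i}}t_i)_i$. Since $D_\eps^{-1}\Phi_m(\eps^at)\to\wh\Phi_n(t)$ in $C^\infty$, we have
\[ \eps^{\,a\cdot\ee-\sum\nu_k}\,(\det D\Phi_m)(\eps^at)\to\det D\wh\Phi_n(t)\not\equiv0.\]
Thus the minimum of $a\cdot(\deg\beta+\ee)$, over the monomials occurring in $\det D\Phi_m$, equals the minimum of $a$ on $\PP$. This statement does not depend on the coordinates used to compute the determinant. As it holds for all $a$, all points $\deg\beta+\ee$ lie in $\PP$. Now choose $a$ such that $b$ is the only minimizer on $\PP$.
\end{proof}

Let us return to the double fibration. Choose a coordinate function $\xi_1$ on $N_2$ whose pullback has nonzero derivative along $\ker T\pi_1$, and similarly $\xi_2$ on $N_1$. We use the same letters for the pullbacks to $M$, and normalize the vector fields by
\[ X_j\xi_k=\delta_{jk}.\]
Then $(\pi_j,\xi_j)$ is a chart on $M$ in which $X_j=\p/\p\xi_j$. Lengths on the fibers of $\pi_j$ are measured with $d\xi_j$. The map $\pi_{j_n}\circ\Phi_x$ does not depend on $t_n$; we denote it by
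\[ \varphi_x(t_1,\ldots,t_{n-1})\in N_{j_n},\qquad\text{and put}\quad J_x=\det D\varphi_x.\]
In the chart $(\pi_{j_n},\xi_{j_n})$ we have $\det D\Phi_x=J_x$. If $t_i=0$ with $1<i<n$, the columns $i-1$ and $i+1$ of $D\Phi_x$ coincide. Therefore
\begin{equation}\label{eq:factor}
J_x(t)=t_2\cdots t_{n-1}\,G_x(t),
\end{equation}
with $G$ smooth in $(x,t)$. For a vertex $b$, Proposition \ref{prop:newton} gives a multi-index $\beta$ with
\begin{equation}\label{eq:beta}
\p^\beta J_m(0)\ne0,\qquad\deg\beta=b-\ee,\qquad\beta_2,\ldots,\beta_{n-1}\ge1.
\end{equation}

\section{Rescaling}
\subsection{Three lemmas on functions}
We begin with versions of known facts, and include the short proofs. The first is based on the method of Carbery-Christ-Wright \cite{CCW}.

\begin{lemma}\label{lem:sublevel}
Suppose $|\p^\gamma F|\ge1$ on a box in $\R^d$ containing a product $S_1\times\cdots\times S_d$, where $|S_i|\le v_i$. Let $T$ be a subset of this product with $|T|\ge\theta\,v_1\cdots v_d$. Then $|F|\ge c\,\theta^Cv^\gamma$ on at least half of $T$. The constants $c,C>0$ depend only on $\gamma$.
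\end{lemma}
\begin{proof}
It suffices to prove this lower bound for $\sup_T|F|$, since one may then apply it to a sublevel set. Consider the grids formed by choosing $\gamma_i+1$ points in each $S_i$, and give each point the measure $dt/v_i$. By H\"older's inequality, applied in one variable after another, the grids contained in $T$ have measure at least $\theta^g$, where $g=\prod(\gamma_i+1)$. The grids in which two points of some $S_i$ are within $\tau v_i$ of each other have measure $\lesssim\tau$. Hence there is a grid in $T$ whose points are separated by $\tau v_i$, with $\tau\gtrsim\theta^g$. The divided difference of $F$ over this grid is an average of $\p^\gamma F/\gamma!$, and its absolute value is $\lesssim\sup_T|F|\prod(\tau v_i)^{-\gamma_i}$.
\end{proof}

The second lemma combines Taylor approximation with B\'ezout's theorem, as in \cite{TW}.

\begin{lemma}\label{lem:bezout}
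Let $B\subset\R^n$ be a cube, and let $\phi$ range over a bounded subset of $C^\infty(2B,\R^n)$. Given $\eps>0$, every point has $\lesssim\tau^{-\eps}$ preimages in $\{u\in B\colon|\det D\phi(u)|\ge\tau\}$, for $0<\tau\le1$.
\end{lemma}
\begin{proof}
Let $u$ be such a preimage of $y$. Then $\|D\phi(u)^{-1}\|\lesssim\tau^{-1}$. By the contraction principle, there are $c,c'>0$ with the following properties. The map $\phi$ is injective on the ball of radius $c\tau$ around $u$. If $P$ is within $c'\tau^2$ of $\phi$ in $C^1$ on this ball, then $P=y$ has a nondegenerate solution in the ball of half the radius. These smaller balls are disjoint, so we may assume that $\tau$ is small, and also that $\eps<1$.

Cover $B$ by $\lesssim\tau^{-\eps}$ cubes of side $\tau^{\eps/n}$. On the double of each cube, $\phi$ is within $c'\tau^2$ in $C^1$ of a Taylor polynomial $P$ of degree $N=\lceil3n/\eps\rceil$. By B\'ezout's theorem, $P=y$ has at most $N^n$ nondegenerate solutions.
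\end{proof}

The third lemma is a form of an inequality of Gressman \cite{Gr}.

\begin{lemma}\label{lem:poly}
Let $N\ge1$, and let $S\subset\R$ be bounded, with $|S|>0$. Suppose that every interval of length $\rho$ meets $S$ in measure at most $|S|/(4N(N+1))$. Then the points $s\in S$ such that
\begin{equation}\label{eq:typical}
\int_S|P|\ge c_N\,|S|\,\rho^k\,|P^{(k)}(s)|\quad\text{for all $k\ge0$ and all $P$ of degree $\le N$}
\end{equation}
have measure at least $|S|/2$. Here $c_N>0$ depends only on $N$.
\end{lemma}
\begin{proof}
Give the polynomials of degree $\le N$ the norm $\|P\|=|S|^{-1}\int_S|P|$. Let $P_0,\ldots,P_N$ be an Auerbach basis, so that $\|P_i\|=1$ and the coefficients of any $P$ are bounded by $\|P\|$. Remove from $S$ the points within $\rho/2$ of a complex root of some $P_i$, and the points where $\sum|P_i|>4(N+1)$. Each of these sets has measure at most $|S|/4$. At the remaining points $|P_i^{(k)}(s)|\le(2N/\rho)^k|P_i(s)|$, and \eqref{eq:typical} follows.
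\end{proof}

Note that the hypothesis always holds for $\rho\le|S|/(4N(N+1))$.

\subsection{Adapted charts}
For $\lambda\in(0,1]^2$ and $d\in\R^2$ we write $\lambda^d=\lambda_1^{d_1}\lambda_2^{d_2}$, and $\lambda u=(\lambda_{j_i}u_i)_i$ for $u\in\R^n$.

\begin{definition}
Let $A\ge1$. A pair $\lambda\in(0,1]^2$ is \emph{$A$-admissible} if, for both orderings $(j,k)$ of $\{1,2\}$, either $\lambda_j\ge\lambda_k^A$ or $\mathsf{E}_j$ is tame.
\end{definition}

We will use the following consequence of Street's theorem \cite[Theorem 4.1]{Str}, which builds on \cite{NSW,TW}. Let $Z_1,\ldots,Z_q$ be vector fields spanning the tangent bundle of an open subset of $\R^n$, with
\[ [Z_i,Z_k]=\sum_lc_{ik}^lZ_l.\]
Suppose they depend on a parameter, in such a way that the $Z_i$ and the $c^l_{ik}$ stay bounded in $C^\infty$. Then, for $x$ in a compact subset, there is an embedding $\Psi$ of the unit ball with $\Psi(0)=x$ such that the $\Psi^*Z_i$ are bounded in $C^\infty$, and some $n$ of them have determinant bounded away from zero. All bounds are uniform in $x$ and in the parameter.

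\begin{proposition}\label{prop:charts}
Given $A\ge1$, the following holds for all sufficiently small $\delta>0$. For $x$ in a neighborhood of $m$ and $2A$-admissible $\lambda$, there is a factorization
\[ \Phi_x(\lambda u)=\Psi(\phi(u)),\qquad|u_i|\le4n\delta,\]
with $\Psi$ an embedding of the unit ball, and there is a number $V>0$, such that uniformly in $x,\lambda$:
\begin{enumerate}
\item[(a)] $\phi$ and $\log(|\det D\Psi|/V)$ are bounded in $C^\infty$;
\item[(b)] $|\p^\gamma\det D\phi|\gtrsim1$ on the whole cube, for some $\gamma$ with $|\gamma|\lesssim1$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume $\lambda_1\le\lambda_2$. Put $Z_w=\lambda^{\deg w}X_w$. We claim that if $d_0$ is large enough, every $Z_w$ is, near $m$, a combination of the $Z_{w'}$ of length at most $d_0$, with coefficients bounded in $C^\infty$.

Let $w$ have length greater than $d_0$. Choose a frame near $m$ consisting of brackets of length at most $d$. If $\lambda^{\deg w}\le\lambda_1^d$, expand $X_w$ in this frame. This applies if $\lambda_1\ge\lambda_2^{2A}$ and $d_0\ge2Ad$, and it also applies if $\deg_1w\ge d$. In the remaining case $\mathsf{E}_1$ is tame and $i=\deg_1w<d$. The module $\HH^{e_1}_{-i}$ is generated near $m$ by brackets $X_{w'}$ with $\deg_1w'\le i$, of length at most some $d'$. If $d_0\ge d+d'$, these words also satisfy $\deg_2w'\le\deg_2w$, so $\lambda^{\deg w}\le\lambda^{\deg w'}$. This proves the claim.

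Hence Street's theorem applies to the $Z_w$ of length at most $d_0$. Let $\Psi$ be the resulting chart, and $V=|\det D\Psi(0)|$. The map $\phi$ is given by the alternating flows of $\Psi^*Z_1,\Psi^*Z_2$, so it is defined and bounded in $C^\infty$ on a fixed cube. Since the $\Psi^*Z_w$ span uniformly, a function on the ball is bounded in $C^\infty$ if its iterated derivatives along them are bounded. The identity
\[ (\Psi^*Z_w)\log|\det D\Psi|=\Psi^*(\on{div}Z_w)-\on{div}(\Psi^*Z_w)\]
now gives (a).

Any $C^\infty$ limit of the pairs $\Psi^*Z_1,\Psi^*Z_2$ is bracket generating. It is also linearly independent, because the functions $\Psi^*\xi_j/\lambda_j$ have bounded gradients and are dual to the pair. By Proposition \ref{prop:newton} and compactness, some derivative of $\det D\phi$ of bounded order is $\gtrsim1$ at the origin. For small $\delta$ this gives (b).
\end{proof}

\subsection{The image of a box}
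Fix $A$, a vertex $b$, and $\delta\le1$ as in Proposition \ref{prop:charts}. For an $A$-admissible pair $\alpha$ and $\Lambda\ge2$, put
\begin{equation}\label{eq:box}
L_j=\min(\Lambda\alpha_j,\delta),\qquad Q=\prod_{i<n}[-L_{j_i},L_{j_i}],\qquad\Pi=\prod_{i<n}\alpha_{j_i},
\end{equation}
and
\[ \mu=\alpha^b/\alpha_{j_n}=\Pi\,\alpha^{b-\ee}.\]

\begin{proposition}\label{prop:image}
There is a constant $K$ such that for all $\alpha,\Lambda$ as above and all $x$ near $m$, one of the following holds.
\begin{enumerate}
\item[(a)] Every $T\subseteq Q$ with $|T|\ge\Lambda^{-1}\Pi$ satisfies $|\varphi_x(T)|\gtrsim\Lambda\mu$.
\item[(b)] For every $\gamma$ we have $|\p^\gamma J_x|\le C_\gamma\Lambda^K\alpha^{b-\ee}\prod_iL_{j_i}^{-\gamma_i}$ on $Q$. Moreover, for every $\eps>0$ and every $T\subseteq Q$,
\begin{equation}\label{eq:area}
\int_T|J_x|\le C_\eps\Lambda^\eps|\varphi_x(T)|+2^n\Lambda^{-1}\mu.
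\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
We first choose a $2A$-admissible $\lambda$ with
\[ \alpha_j\le L_j/\delta\le\lambda_j\lesssim\Lambda^{2A}\alpha_j.\]
Say $\alpha_1\le\alpha_2$. If $\mathsf{E}_1$ is tame, take $\lambda_j=L_j/\delta$. Otherwise $\alpha_1\ge\alpha_2^A$. If $\Lambda/\delta\le\alpha_2^{-1/2}$ the same choice works, since $\lambda_1\ge\alpha_2^A\ge\lambda_2^{2A}$. If not, then $\alpha_1^{-1}\le(\Lambda/\delta)^{2A}$, and we take $\lambda=(1,1)$. Let $\Psi,\phi,V$ be as in Proposition \ref{prop:charts}, so that
\begin{equation}\label{eq:chain}
\lambda^{\ee}J_x(\lambda u)=\det D\Psi(\phi(u))\,\det D\phi(u).
\end{equation}

Let $T$ be as in (a), and put $T^*=T\times[-L_{j_n},L_{j_n}]$. The corresponding set of parameters $u$ lies in the cube $|u_i|\le\delta$ and has measure $\gtrsim\Lambda^{-C}$. By Lemma \ref{lem:sublevel}, we have $|\det D\phi|\gtrsim\Lambda^{-C}$ on half of this set, with a larger $C$. Lemma \ref{lem:bezout} and the area formula then give $|\Phi_x(T^*)|\gtrsim\Lambda^{-C}V$, after increasing $C$ once more. On the other hand $\xi_{j_n}$ varies by at most $2nL_{j_n}$ on $\Phi_x(T^*)$, so
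\[ |\Phi_x(T^*)|\lesssim\Lambda\alpha_{j_n}|\varphi_x(T)|.\]
Thus (a) holds if $V\ge\Lambda^K\alpha^b$, where $K=C+2$.

Suppose instead that $V<\Lambda^K\alpha^b$. The bounds on the derivatives follow from \eqref{eq:chain}. Where $|J_x|\ge\Lambda^{-n}\alpha^{b-\ee}$, the same identity gives $|\det D\phi|\gtrsim\Lambda^{-n-K}$. A solution $t\in Q$ of $\varphi_x(t)=y$ extends to a solution of $\Phi_x(t,t_n)=(y,\xi_{j_n}(x))$ with $|t_n|\le nL_{j_n}$. By Lemma \ref{lem:bezout}, the multiplicity of $\varphi_x$ on this part of $Q$ is therefore at most $C_\eps\Lambda^\eps$. The rest of $Q$ contributes at most $\Lambda^{-n}\alpha^{b-\ee}|Q|\le2^n\Lambda^{-1}\mu$ to the integral in \eqref{eq:area}.
\end{proof}

\section{Endpoint estimates}
\subsection{Statement of results}
We denote by $L^{p,r}$ the Lorentz spaces, and by $r'$ the exponent conjugate to $r$.

\begin{theorem}\label{th:main}
Consider a smooth double fibration by curves that is bracket generating at $m$. Let $b\in\PP$, and suppose that every unbounded edge containing $b$ is tame. Define $p_1,p_2$ by \eqref{eq:exponents}. Then $m$ has a neighborhood $U$ such that
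\[ |\B(f_1,f_2)|\lesssim\|f_1\|_{L^{p_1,r}}\|f_2\|_{L^{p_2,r'}},\qquad p_1\le r\le p_2'.\]
\end{theorem}

Taking $r=p_1$ gives \eqref{eq:strong}, since $p_1'\ge p_2$. Together with Examples \ref{ex:tame} and the necessary condition from \cite{TW}, we obtain:

\begin{corollary}\label{cor:analytic}
Suppose in addition that the double fibration is real analytic, or of finite type on both sides. Then \eqref{eq:strong} holds on some neighborhood of $m$ if and only if $b\in\PP$.
\end{corollary}

\begin{example}
Let $d=n-1$. Suppose that $X_2$ and the $\on{ad}_{X_2}^kX_1$ for $0\le k<d$ form a basis at $m$, and likewise with the indices reversed. This is an open condition, satisfied by the translates of the moment curve in $\R^d$. The polygon contains $b=(d,1+\binom d2)$, so the averaging operator is locally bounded
\[ L^{\frac{d+1}{2}}\to L^{\frac{d(d+1)}{2(d-1)}}.\]
Thus the endpoint estimate of \cite{St1} persists under arbitrary small smooth perturbations of the family of curves.
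\end{example}

Theorem \ref{th:main} will be deduced from an estimate for special sets. Let $\{j,k\}=\{1,2\}$, and recall that $\xi_k$ is a coordinate on $N_j$. We call $E_j\subseteq\pi_j(U)$ \emph{uniform of level $\sigma_j\in\Z$} if each of its non-empty slices $E_j\cap\{\xi_k=s\}$ has $(n-2)$-dimensional measure in $[2^{\sigma_j},2^{\sigma_j+1})$. Given uniform sets $E_1,E_2$, let
\[ \Omega=U\cap\pi_1^{-1}(E_1)\cap\pi_2^{-1}(E_2).\]
Assuming $|\Omega|>0$, we put
\[ \alpha_j=\frac{|\Omega|}{|E_j|},\qquad v_j=|\xi_j(E_k)|,\qquad R=\max\Big(2,\frac{v_1}{\alpha_1},\frac{v_2}{\alpha_2}\Big).\]
The $\pi_j$-fibers meet $\Omega$ in length at most $v_j$, hence $\alpha_j\lesssim v_j$. We always take $U$ so small that $\alpha_j,v_j\le1$.

\begin{proposition}\label{prop:gain}
Given $A\ge1$, there is a neighborhood $U$ of $m$ with the following property. For all uniform sets $E_1,E_2$ such that $\alpha$ is $A$-admissible, and all $b\in\PP$,
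\begin{equation}\label{eq:gain}
|\Omega|\gtrsim R^{1/3}\alpha^b.
\end{equation}
The same holds for any smaller neighborhood.
\end{proposition}

\subsection{Proof of Proposition \ref{prop:gain}}
Since $\alpha_j\le1$, the maximum of $\alpha^b$ over $\PP$ is attained at a vertex. So we may fix a vertex $b$. We may also assume that
\[ Z=|\Omega|/\alpha^b\]
satisfies $Z\le R$. Note that $|E_{j_n}|=Z\mu$ for both alternating sequences.

In addition to the times $t_i$, we will use the variables
\[ s_i=\xi_{j_i}(x)+\sum_{k\le i,\ j_k=j_i}t_k,\qquad1\le i<n.\]
Thus $s_i$ is the value of $\xi_{j_i}$ after the $i$-th flow. This change of variables preserves measure, and its linear part preserves degrees. By \eqref{eq:factor} and \eqref{eq:beta}, there is a multi-index $\gamma$ with
\[ \deg\gamma=b-\ee-\sum_{1<i<n}e_{j_i}\]
such that $\p_s^\gamma G_m\ne0$ at $t=0$. We choose $\delta$, and then $U$, so small that Proposition \ref{prop:image} applies, each $\xi_j$ varies by at most $\delta$ on $U$, and
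\begin{equation}\label{eq:lower}
|\p^\beta J_x(0)|\gtrsim1,\qquad|\p_s^\gamma G_x(t)|\gtrsim1\qquad\text{for }x\in U,\ |t_i|\le2\delta.
\end{equation}
This is to hold for all vertices and both sequences.

The argument has two parts. We first show that the fibers of $\Omega$ are concentrated in intervals of length $R^C\alpha_j$. Let $x_0$ be a uniformly distributed random point of $\Omega$. For $i=1,\ldots,n-1$, choose $x_i$ according to the conditional distribution of $x_0$ on the $\pi_{j_i}$-fiber through $x_{i-1}$, and write $x_i=e^{t_iX_{j_i}}(x_{i-1})$. Each step is reversible. Hence every $x_i$ is uniformly distributed, and the reversed chain is again associated with one of the two alternating sequences. By the definition of $\alpha_j$,
\begin{equation}\label{eq:thin}
\on{Prob}\big(\text{the $\pi_j$-fiber through $x_i$ meets $\Omega$ in length}<\theta\alpha_j\big)\lesssim\theta.
\end{equation}

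\begin{lemma}\label{lem:short}
There are constants $c>0$ and $C_0\ge1$ such that for $\Lambda\ge C_0R^{C_0}$,
\[ \on{Prob}\big(\max_i|t_i|/\alpha_{j_i}>\Lambda\big)\lesssim\Lambda^{-c}.\]
\end{lemma}
\begin{proof}
If the maximum is attained at $i=1$, then for the reversed chain it is attained at $i=n-1\ge2$. Summing over dyadic values of $\Lambda$, it therefore suffices to consider the event
\[ |t_i|\le\Lambda\alpha_{j_i}\ \text{ for all }i,\qquad|t_i|>\tfrac12\Lambda\alpha_{j_i}\ \text{ for some }i\ge2,\]
and to show that its probability $q$ is at most $\Lambda^{-c}$.

If the fiber used in the $i$-th step meets $\Omega$ in length at least $\theta\alpha_{j_i}$, then the conditional density of $t_i$ is $\lesssim(\theta\alpha_{j_i})^{-1}$. Let $\theta$ be a small constant times $q$. By \eqref{eq:thin}, the event retains probability $q/2$ if we also require that all these lengths are at least $\theta\alpha_{j_i}$, and that $|t_i|\ge\theta^2\alpha_{j_i}$ for all $i$. Fixing a suitable value $x$ of $x_0$, we obtain a set $T\subseteq Q$ with
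\[ |T|\gtrsim q^n\Pi,\qquad\varphi_x(T)\subseteq E_{j_n},\qquad|t_2\cdots t_{n-1}|\gtrsim q^{2n}\Lambda\prod_{1<i<n}\alpha_{j_i}\ \text{ on }T.\]
On $T$, the variable $s_i$ lies in a fixed set of measure at most $R\alpha_{j_i}$. By Lemma \ref{lem:sublevel} and \eqref{eq:lower}, we have $|G_x|\gtrsim(q/R)^C\alpha^{\deg\gamma}$ on half of $T$. Using \eqref{eq:factor}, and increasing $C$ so that $C\ge n$, we find
\[ \int_T|J_x|\gtrsim(q/R)^C\Lambda\mu.\]

Put $c=1/(8C)$, and suppose $q>\Lambda^{-c}$ and $R\le\Lambda^c$. The right hand side is then at least $\Lambda^{3/4}\mu$. For large $\Lambda$, either alternative of Proposition \ref{prop:image} gives $|\varphi_x(T)|\gtrsim\Lambda^{1/2}\mu$. Hence $\Lambda^{1/2}\lesssim Z\le R\le\Lambda^c$, which is impossible for large $\Lambda$.
\end{proof}

We now turn to the second part. Let $\eps>0$ be small, and put
\[ \Lambda=C_1R^{C_0},\qquad\kappa=\Lambda^{-\eps}.\]
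The constant $C_1$ is large and is chosen last. Implied constants may depend on $\eps$, but until the final line they do not depend on $C_1$. Exponents denoted by $C$ depend on neither.

With $L_j$ as in \eqref{eq:box}, partition the $\xi_j$-axis into intervals of length $\kappa L_j$. This divides the fibers of $\pi_j$ into \emph{$j$-cells}. Call a $j$-cell \emph{heavy} if it meets $\Omega$ in length at least $\kappa^2\alpha_j$. We claim that most points of $\Omega$ lie on heavy cells.

To see this, consider a chain with $j_1=j$. By Lemma \ref{lem:short} and \eqref{eq:thin}, outside an event of probability $\lesssim\Lambda^{-c}+\kappa^{1/2}$ we have $|t_1|\le L_j$, and the fiber meets $\Omega$ in length at least $\kappa^{1/2}\alpha_j$. There are $\lesssim\kappa^{-1}$ cells within distance $L_j$ of $x_0$. On such a fiber, those which are not heavy have total conditional probability $\lesssim\kappa^{1/2}$. Since $x_1$ is uniformly distributed, the claim follows. For large $C_1$, the set $\Omega'\subseteq\Omega$ of points whose $1$-cell and $2$-cell are both heavy thus has measure at least $|\Omega|/2$.

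Exchanging the indices if necessary, we may assume $v_1\gtrsim R\alpha_1$. Since $\Lambda\ge R$ and $\delta\ge v_1$, this gives $L_1\gtrsim R\alpha_1$. Hence we can subdivide the intervals on the $\xi_1$-axis into equal intervals of length $\rho$, where
\begin{equation}\label{eq:rho}
\kappa R^{1/2}\alpha_1\lesssim\rho\le R^{1/2}\alpha_1.
\end{equation}
This divides the $1$-cells into \emph{subcells}, which we call heavy if they meet $\Omega$ in length at least $\kappa^3\alpha_1$. There are two cases.
\begin{enumerate}
\item[(I)] At least half of $\Omega'$ lies on heavy subcells. Let $\Omega''$ be this part. In this case, we use the subcells in place of the $1$-cells from now on, and put $\ell_1=\kappa^3\alpha_1$.
\item[(II)] At least half of $\Omega'$ lies on subcells that are not heavy. Let $\Omega''$ be this part, and put $\ell_1=\kappa^2\alpha_1$.
\end{enumerate}
In both cases, put $\ell_2=\kappa^2\alpha_2$. Every $j$-cell meeting $\Omega''$ meets $\Omega$ in length at least $\ell_j$. Consequently, if $\Omega^*\subseteq\Omega''$ has measure $\gtrsim|\Omega|$, then at least half of $\Omega^*$ lies on $j$-cells that meet $\Omega^*$ in a set $S$ of length $\gtrsim\ell_j$. Indeed, the cells meeting $\Omega^*$ in length less than $\theta\ell_j$ account for measure $\lesssim\theta|\Omega|$.

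Let $K$ be as in Proposition \ref{prop:image}, and fix $N\ge|\beta|$ with
\[ (N+1)\eps\ge K+n.\]
Lemma \ref{lem:poly} applies to the sets $S$ just described, with a radius $\rho_j\gtrsim\ell_j$. In Case (II) we can do better for $j=1$. An interval of length $\rho$ meets $S$ in length at most $2\kappa^3\alpha_1\lesssim\kappa|S|$, so for large $C_1$ we may take $\rho_1=\rho$.

In Case (I) we use the alternating sequence with $j_n=2$, and in Case (II) the one with $j_2=1$. Define sets
\[ \Omega''=\Omega_{n-1}\supseteq\Omega_{n-2}\supseteq\cdots\supseteq\Omega_0\]
as follows. A point of $\Omega_i$ belongs to $\Omega_{i-1}$ if its $j_i$-cell meets $\Omega_i$ in a set $S$ of length $\gtrsim\ell_{j_i}$, and \eqref{eq:typical} holds at this point for the set $S$ and the radius $\rho_{j_i}$. By the preceding remarks, $|\Omega_{i-1}|\gtrsim|\Omega_i|$.

Pick $x\in\Omega_0$. Let $T$ be the set of all $(t_1,\ldots,t_{n-1})$ such that, starting from $x$, the $i$-th flow stays in one $j_i$-cell and ends in $\Omega_i$, for each $i$. Then
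\[ T\subseteq\kappa Q,\qquad|T|\gtrsim\kappa^{3n}\Pi,\qquad\varphi_x(T)\subseteq E_{j_n}.\]
Let $P$ be the Taylor polynomial of $J_x$ at $0$ of degree $N$. Apply \eqref{eq:typical} successively in the variables $t_{n-1},\ldots,t_1$. At the $i$-th step we take $k=\beta_i$ and evaluate at $t_i=0$, which corresponds to a point of $\Omega_{i-1}$. This gives
\[ \int_T|P|\gtrsim|\p^\beta J_x(0)|\prod_{i<n}\ell_{j_i}\rho_{j_i}^{\beta_i}.\]
Using \eqref{eq:lower}, together with \eqref{eq:rho} and $\beta_2\ge1$ in Case (II), we obtain
\[ \int_T|P|\gtrsim\kappa^C\,\Gamma\mu,\qquad\Gamma=\begin{cases}1&\text{in Case (I),}\\R^{1/2}&\text{in Case (II).}\end{cases}\]
We may assume $C\ge3n$ and $C\eps<1/2$. If alternative (b) of Proposition \ref{prop:image} holds, Taylor's theorem gives
\[ \int_T|J_x-P|\lesssim\Lambda^K\kappa^{N+1}\alpha^{b-\ee}|Q|\lesssim\Lambda^{-1}\mu.\]
For large $C_1$, it then follows from \eqref{eq:area} that
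\begin{equation}\label{eq:final}
|\varphi_x(T)|\gtrsim\kappa^{C+1}\Gamma\mu.
\end{equation}
If alternative (a) holds, \eqref{eq:final} is immediate.

In Case (II), this shows $Z\gtrsim\kappa^{C+1}R^{1/2}$. In Case (I), the coordinate $\xi_1$ stays in a single interval of length $\rho$ during all the flows, because $X_2\xi_1=0$. Since $E_2$ is uniform,
\[ |\varphi_x(T)|\le\frac{2\rho}{v_1}\,|E_2|\lesssim R^{-1/2}Z\mu,\]
and we reach the same conclusion. Finally, taking $\eps$ so small that $C_0(C+1)\eps\le1/6$, we obtain $Z\gtrsim R^{1/3}$.\qed

\subsection{Proof of Theorem \ref{th:main}}
We first show that for the given $b$ there are $U$ and $c>0$ such that
\begin{equation}\label{eq:allsets}
|\Omega|\gtrsim R^c\alpha^b
\end{equation}
for \emph{all} uniform sets. If both edges are tame, this is Proposition \ref{prop:gain}.

Suppose $\mathsf{E}_1$ is not tame. Then $b\notin\mathsf{E}_1$, so the interior of $\PP$ contains a point $b'$ with $b_1'<b_1$ and $b_2'\ge b_2$. The Tao-Wright estimate for $b'$, applied to characteristic functions, says that $|\Omega|\gtrsim\alpha^{b'}$. Put $c=(b_1-b_1')/2$, and let $A\ge(b_2'-b_2)/c$. If $\alpha_1<\alpha_2^A$, then
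\[ |\Omega|\gtrsim\alpha^{b'}\ge\alpha_1^{-c}\alpha^b\gtrsim R^c\alpha^b.\]
The edge $\mathsf{E}_2$ is treated in the same way. For large $A$, this proves \eqref{eq:allsets} whenever $\alpha$ is not $A$-admissible, and Proposition \ref{prop:gain} covers the rest.

Next, write
\[ |\Omega|=\eta\,|E_1|^{1/p_1}|E_2|^{1/p_2},\qquad h_j=\lfloor\log_2|E_j|\rfloor,\qquad H=\frac{h_1}{p_1'}+\frac{h_2}{p_2'}.\]
Then $|\Omega|/\alpha^b=\eta^{1-b_1-b_2}$. Thus \eqref{eq:allsets} shows that $\eta\lesssim1$ and $1\lesssim v_j/\alpha_j\lesssim\eta^{-C}$. On the other hand, for $\{j,k\}=\{1,2\}$, the number $v_j$ is comparable to $2^{h_k-\sigma_k}$, and therefore $v_j/\alpha_j$ is comparable to $\eta^{-1}2^{H-\sigma_k}$. We conclude that, with a new $c>0$,
\begin{equation}\label{eq:kernel}
\B(1_{E_1},1_{E_2})\lesssim2^{-c|\sigma_1-H|-c|\sigma_2-H|}\ |E_1|^{1/p_1}|E_2|^{1/p_2}.
\end{equation}
Regard the first factor on the right as a matrix, with rows indexed by $(h_1,\sigma_1)\in\Z^2$ and columns by $(h_2,\sigma_2)\in\Z^2$. Since $b_1,b_2\ge2$, we have $p_1,p_2>1$, so both coefficients in $H$ are nonzero. Hence the row sums and column sums are bounded. By Schur's test, the matrix defines a bounded bilinear form on $\ell^r\times\ell^{r'}$.

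It remains to decompose general functions, which we may take to be supported in $\pi_j(U)$. Up to a null set, the level set $F_k=\{2^k\le|f_1|<2^{k+1}\}$ is a disjoint union of uniform sets $F_{k,\sigma}$ of level $\sigma$. Put
\[ a_{h,\sigma}=\sum_k2^k|F_{k,\sigma}|^{1/p_1},\]
where the sum is over those $k$ for which $\lfloor\log_2|F_{k,\sigma}|\rfloor=h$. This sum is comparable to its largest term. Since $r\ge p_1$, it follows that
\[ \sum_{h,\sigma}a_{h,\sigma}^r\lesssim\sum_{k,\sigma}2^{kr}|F_{k,\sigma}|^{r/p_1}\le\sum_k2^{kr}|F_k|^{r/p_1}\lesssim\|f_1\|_{L^{p_1,r}}^r.\]
Since $r'\ge p_2$, the corresponding sequence for $f_2$ has $\ell^{r'}$-norm $\lesssim\|f_2\|_{L^{p_2,r'}}$. By \eqref{eq:kernel}, $|\B(f_1,f_2)|$ is bounded by a constant times the value of the above bilinear form on these two sequences. This proves the theorem.\qed

\begin{remark}
Tameness was used only in Proposition \ref{prop:charts}, to rescale when one of $\lambda_1,\lambda_2$ is smaller than every fixed power of the other. We do not know whether Theorem \ref{th:main} remains true on a non-tame edge.
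\end{remark}

\end{document}
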